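# Finiteness theorems for quaternion-Kähler manifolds of negative scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a noncollapsed quaternion-Kähler manifold with nonzero scalar curvature has bounded curvature. It follows that in each dimension there are only finitely many closed negative quaternion-Kähler manifolds of bounded normalised diameter. In dimension four we remove the diameter bound: there are only finitely many closed anti-self-dual Einstein manifolds with scalar curvature −12 and bounded Euler characteristic. We also prove that a complete hyperkähler manifold with Euclidean volume growth and exact Kähler forms is flat.

## 1. Introduction

A *quaternion-Kähler* (QK) manifold is a connected Riemannian manifold $(M^{4n},g)$ with holonomy in $\mathrm{Sp}(n)\mathrm{Sp}(1)$. For $n=1$ we require instead that $M$ be oriented and Einstein with $W^+=0$. Every QK manifold is Einstein. We put $\nu=\mathrm{scal}/(4n(n+2))$.

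The central problem is to classify the closed QK manifolds with $\nu\neq0$. For $\nu>0$, LeBrun and Salamon [LS] proved finiteness in each dimension and conjectured that all examples are symmetric. Homma and Semmelmann [HS] reduced the stability and infinitesimal rigidity of these manifolds to spectral questions. Proofs of the LeBrun–Salamon conjecture have since appeared in the preprints [O, HLW]. We do not use them.

The case $\nu<0$ is open, and all known closed examples are locally symmetric. The twistor space is no longer Fano, so the algebraic methods of the positive case do not apply. The best previous results on the size of this class are the following.

* Closed examples are locally rigid. For $n\ge2$ see Horan [Ho] and Kröncke–Semmelmann [KS]; for $n=1$ see Fine [F1] and Fine–Krasnov–Singer [FKS].
* There are finitely many *locally symmetric* examples of bounded volume (Wang [W]).
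* For $n=1$, Fine [F2] excluded ALE bubbles and deduced smooth compactness in the noncollapsed regime of bounded diameter. See also Biquard's obstruction [Bi].
* Complete noncompact examples come in infinite-dimensional families [L], and non-symmetric ones can have ends of finite volume [Co].

We prove two negative counterparts of the LeBrun–Salamon finiteness theorem.

**Theorem 1.** *For every $n\geq1$ and $D>0$ there are, up to isometry, only finitely many closed QK manifolds of dimension $4n$ with $\nu=-1$ and diameter at most $D$.*

No bound on curvature, volume or topology is assumed.

**Theorem 2.** *For every $\chi_0$ there are, up to isometry, only finitely many closed anti-self-dual Einstein four-manifolds with $\mathrm{scal}=-12$ and Euler characteristic at most $\chi_0$.*

Together with Hitchin's classification in the positive case [Be, 13.30], this shows that **a closed four-manifold carries only finitely many half-conformally flat Einstein metrics of nonzero scalar curvature**, up to isometry and scale. Theorem 2 contains Wang's theorem for closed real and complex hyperbolic four-manifolds. It fails for general Einstein metrics, by Dehn filling [A].

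Both theorems rest on a local estimate.

**Theorem 3.** *Let $M^{4n}$ be QK with $0<|\nu|\le1$. If $B_1(p)$ has compact closure and volume at least $v>0$, then $|\mathrm{Rm}|(p)\le C(n,v)$.*

Thus every noncollapsed limit of complete QK manifolds with $\nu=\pm1$ is smooth. In particular, these manifolds cannot be produced by desingularising an orbifold, as in the Kummer and Joyce constructions. The estimate is uniform as $\nu\to0$, although the Eguchi–Hanson metric shows that it fails at $\nu=0$. The underlying rigidity statement is the following.

**Theorem 4.** *A complete hyperkähler manifold with Euclidean volume growth whose three Kähler forms are exact is isometric to $\mathbb R^{4n}$.*

So $\mathbb R^{4n}$ has no nonflat complete hyperkähler metric of Euclidean volume growth. By contrast, $\mathbb C^k$ has such Calabi–Yau metrics for $k\ge3$, by work of Li, Conlon–Rochon and Székelyhidi (see [Ch]).

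To my knowledge Theorem 2 is new, and Theorems 1, 3 and 4 are new for $n\ge2$. For $n=1$ the latter three are essentially due to Fine [F2] and Kronheimer [Kr]. We do not decide whether all closed negative QK manifolds are locally symmetric, and we do not remove the diameter bound for $n\geq2$.

## 2. Conventions and quoted results

Let $Q$ be the quaternionic bundle, with local frame $I_1,I_2,I_3$ and associated 2-forms $\omega_a$. For cyclic $(a,b,c)$, the structure equations [Be, Ch. 14] are
$$\nabla\omega_a=\alpha_c\otimes\omega_b-\alpha_b\otimes\omega_c,\qquad F_a:=d\alpha_a+\alpha_b\wedge\alpha_c=-\nu\,\omega_a. \tag{1}$$
We regard $\alpha,\omega,F$ as forms with values in $(\mathbb R^3,\times)=\mathfrak{so}(3)$. The integral class $p_1(Q)$ is represented by $\frac1{4\pi^2}\sum F_a\wedge F_a$. We write $\operatorname{avg}_B$ for the average over $B$.

We freely use Bishop–Gromov comparison, Cheeger–Gromov compactness and volume convergence, together with the following results.

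**(R1)** [CC] Let $X^m$ be complete and Ricci-flat with Euclidean volume growth. Every tangent cone at infinity $\mathcal C=\lim (X,R_i^{-2}g,p)$ is a metric cone. If $\operatorname{vol}B_r(y)/r^m$ is constant in $r$, then $y$ is a vertex of $\mathcal C$. If $\mathcal C$ has two vertices, it splits off a line. If it splits off a line, there are harmonic functions $u_i$ on $B_{R_i}(p)$ with
$$u_i(p)=0,\qquad |\nabla u_i|\le C,\qquad \operatorname{avg}_{B_{R_i}(p)}\big||\nabla u_i|-1\big|\to0 .$$

**(R2)** [Ch, Theorems 1.1 and 1.6] On such an $X$, every harmonic 1-form of growth $O(r^s)$ with $s<1$ is exact. If $X$ is also Kähler and $u$ is harmonic on $B_R(p)$, then
$$\operatorname{avg}_{B_r(p)}|\partial\bar\partial u|^2\le C\,r^{-1}R^{-3}\operatorname{avg}_{B_R(p)}u^2\qquad(0<r\le R/2).$$
This is Chiu's estimate with $\delta=1/2$, rescaled.

**(R3)** [SZ, Theorem 1.2] A complete Calabi–Yau manifold with Euclidean volume growth and $|\mathrm{Rm}|=O(r^{-2})$ is asymptotic to a cone with smooth link at some rate $O(r^{-\delta})$, $\delta>0$. For generic small $\delta$, every $f=O(r^{-\delta})$ is the Laplacian of a function that is $O(r^{2-\delta})$ [CH, §2]. These bounds include the corresponding bounds on derivatives.

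**(R4)** A closed QK manifold with $\nu<0$ is isolated among Einstein metrics, modulo diffeomorphisms and scaling. For $n\ge2$ it is strictly stable [KS], and Koiso's criterion [Be, 12.66] applies. For $n=1$ this follows from [FKS].

**(R5)** [CT, Theorem 0.8] There are $\varepsilon,C>0$ such that on a complete four-manifold with $\mathrm{Ric}=-3g$, and for $r\le1$,
$$\int_{B_r(p)}|\mathrm{Rm}|^2\le\varepsilon\quad\Longrightarrow\quad \sup_{B_{r/2}(p)}|\mathrm{Rm}|\le Cr^{-2}.$$
No lower volume bound is needed.

**(R6)** [Fu], [CFG, §§2–4] Suppose complete four-manifolds $M_j$ with $\mathrm{Ric}=-3g$ converge to $X$, with locally uniformly bounded curvature over a connected open set $U\subset X$. Then a dense open subset $U_{\rm reg}$ is a Riemannian manifold of some dimension $d$, and $U_{\rm reg}=U$ if $U$ is an open interval. For a coordinate ball $B\Subset U_{\rm reg}$, the following hold along a subsequence.

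* The part of $M_j$ over $B$ is $B\times(\Gamma_j\backslash N_j)$. Projection to $B$ realises the convergence, and the intrinsic diameters of the fibres tend to zero.
* $N_j$ is a simply connected nilpotent group of dimension $4-d$. The group $\Gamma_j$ acts affinely, and $\Gamma_j\cap N_j$ is a lattice of uniformly bounded index in $\Gamma_j$.
* The lifted metrics differ by $o(1)$, uniformly in every $C^k$, from $N_j$-invariant metrics that descend to the quotient. These converge smoothly to an $N$-invariant metric on $B\times N$, with $N$ nilpotent.

We call $B\times N$ the *local model*. If $M_j$ is oriented and $d\ge2$, the fibres are tori or points, and $\Gamma_j\subset N_j=\mathbb R^{4-d}$.

**(R7)** [KL] A noncompact Ricci limit space containing an open subset isometric to an interval is $\mathbb R$ or $[0,\infty)$.

## 3. Proofs of Theorems 1, 3 and 4

If $\nu=0$, then $Q$ is flat. For a smooth map $f:S^2\to M$, a parallel frame of $f^*Q$ then defines a period $\int_{S^2}f^*\omega\in\mathbb R^3$.

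Call a QK manifold *admissible* if either $\nu\ne0$, or $\nu=0$ and all these periods vanish. Admissibility is preserved by scaling and by passing to covers. By the Hurewicz theorem, a simply connected admissible manifold with $\nu=0$ is hyperkähler with exact Kähler forms.

**Lemma 3.1.** *A smooth pointed limit $X$ of admissible manifolds $M_j$ is admissible.*

*Proof.* The bundles $Q_j$ are parallel, so they subconverge. The only nontrivial case is $0\neq\nu_j\to0$.

Represent a sphere by a map $f:[0,1]^2\to X$ equal to a fixed point $p$ near the boundary, and regard $f$ as a map to $M_j$. Transport a frame of $Q_j$ at $p$ along the curves $t\mapsto f(s,t)$. In the resulting frame the pulled-back connection form is $a(s,t)\,ds$, with $a(s,0)=0$. By (1), $\partial_ta\;dt\wedge ds=-\nu_jf^*\omega^{(j)}$. Hence
$$a=O(|\nu_j|),\qquad \int_0^1a(s,1)\,ds=\nu_j\int f^*\omega^{(j)}.$$

Along $t=1$ the map $f$ is constant. The frame there is a path $R(s)\in\mathrm{SO}(3)$ with $R^{-1}R'=a(s,1)$ and $R(0)=R(1)=\mathrm{Id}$. Integrating this equation gives $\int_0^1a(s,1)\,ds=O(\nu_j^2)$. Therefore $\int f^*\omega^{(j)}=O(|\nu_j|)$, and the period in $X$ vanishes. ∎

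Put $m=4n$, and let $b_m$ be the volume of the Euclidean unit ball. A *bubble* is a complete admissible pointed manifold $(X,p)$ with
$$\nu=0,\qquad |\mathrm{Rm}|\le4,\qquad|\mathrm{Rm}|(p)=1,\qquad \theta(X):=\lim_{r\to\infty}\frac{\operatorname{vol}B_r(p)}{b_mr^m}>0 .$$

**Lemma 3.2.** *Let $M_j$ be admissible with $|\nu_j|\le1$. Suppose that $B_1(y_j)$ is relatively compact, that $|\mathrm{Rm}|(y_j)\to\infty$, and that*
$$\theta:=\limsup_{r\to0}\ \liminf_{j\to\infty}\ \frac{\operatorname{vol}B_r(y_j)}{b_mr^m}>0.$$
*Then there is a bubble $X$ with $\theta(X)\ge\theta$.*

*Proof.* Put $r_j=|\mathrm{Rm}|(y_j)^{-1/4}$. Let $y_j'$ maximise $|\mathrm{Rm}|(y)\,(r_j-d(y,y_j))^2$ on $B_{r_j}(y_j)$. Rescale so that $|\mathrm{Rm}|(y_j')=1$. Then $|\mathrm{Rm}|\le4$ on balls about $y_j'$ whose radii tend to infinity.

Before rescaling, $d(y_j,y'_j)\to0$. So Bishop–Gromov shows that the rescaled balls about $y_j'$ of any fixed radius have volume ratio at least $\theta-o(1)$. Take a smooth limit and apply Lemma 3.1. ∎

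For a symmetric endomorphism $S$, let $S_a=\frac12(S-I_aSI_a)$ be its orthogonal projection to the commutant of $I_a$. Then $\sum_a S_a=S+2PS$, where $P$ is the orthogonal projection to the common commutant. Pairing with $S$ gives
$$|S|^2\le|S_1|^2+|S_2|^2+|S_3|^2. \tag{2}$$

**Lemma 3.3.** *Let $X$ be complete, simply connected and hyperkähler, with Euclidean volume growth. If some tangent cone at infinity splits off a line, then $X=\mathbb R^4\times X'$ as a hyperkähler manifold.*

*Proof.* Take $u_i$ as in (R1). Apply (R2) to each of $I_1,I_2,I_3$ and use (2). This gives
$$\operatorname{avg}_{B_r(p)}|\nabla^2u_i|^2\le \frac{C}{rR_i}\qquad(r\le R_i/2). \tag{3}$$

Put $a_i(r)=\operatorname{avg}_{B_r(p)}|\nabla u_i|$. The Poincaré inequality and volume doubling give $|a_i(r)-a_i(r/2)|\le C(r/R_i)^{1/2}$. Summing over dyadic radii,
$$\big||\nabla u_i|(p)-a_i(\sigma R_i)\big|\le C\sigma^{1/2}\qquad(0<\sigma\le1/2).$$
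For fixed $\sigma$ we have $a_i(\sigma R_i)\to1$. Hence $|\nabla u_i|(p)\to1$.

A subsequence of the $u_i$ converges smoothly on compact sets to a nonconstant function $u$, and $\nabla^2u=0$ by (3). The parallel fields $\nabla u$ and $I_a\nabla u$ give the splitting. ∎

The next proof compares solutions of a Poisson equation with Kähler potentials, in the spirit of [CH].

**Lemma 3.4.** *Theorem 4 holds if in addition $|\mathrm{Rm}|=O(r^{-2})$.*

*Proof.* By (R3), $X$ is asymptotically conical with a generic rate $\delta\in(0,1)$. Correcting $r^2$ by a function that is $O(r^{2-\delta})$, we obtain $u$ with
$$\nabla^2u=2\,\mathrm{Id}+S,\qquad \operatorname{tr}S=0,\qquad S=O(r^{-\delta}).$$
Fix $I=I_a$ and put
$$\beta:=d\big((I\nabla u)^\flat\big)-4\omega_a=g\big((IS+SI)\,\cdot\,,\cdot\big).$$
This form is exact, because $\omega_a$ is. It is primitive of type $(1,1)$, so it is also coclosed.

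Write $\beta=d\gamma$. On the end $\{r\ge2\}$, let $\pi$ be radial projection to $\{r=2\}$. The homotopy formula gives
$$\gamma-d\varphi=\pi^*(\gamma|_{r=2})+\int_2^r\iota_{\partial_r}\beta\,dr,\qquad\varphi=\int_2^r\gamma(\partial_r)\,dr .$$
The right-hand side has norm $O(r^{1-\delta})$. Extending $\varphi$ to $X$, we get a global primitive $\eta=O(r^{1-\delta})$ of $\beta$. By (R3) we can subtract an exact form so that also $d^*\eta=0$, with the same growth.

Then $(dd^*+d^*d)\eta=d^*\beta=0$. By (R2), $\eta$ is exact, so $\beta=0$. Thus $S_a=0$ for all $a$, and $S=0$ by (2). A complete manifold with a function satisfying $\nabla^2u=2g$ is Euclidean. ∎

**Proposition 3.5.** *There are no bubbles.*

*Proof.* Take the least dimension $4n$ in which a bubble exists. Let $\theta_*$ be the supremum of $\theta(X)$ in that dimension. A maximising sequence subconverges smoothly. The limit is admissible by Lemma 3.1, and its volume ratio is at least $\theta_*$ at every radius. So the supremum is attained by a bubble $X$. Passing to the universal cover does not decrease $\theta$. We may therefore assume that $X$ is simply connected, hence hyperkähler with exact Kähler forms.

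Since $X$ is not flat, Lemma 3.4 gives points $y_j$ with $R_j:=d(p,y_j)\to\infty$ and $R_j^2|\mathrm{Rm}|(y_j)\to\infty$. Along a subsequence, $(X,R_j^{-2}g,p)$ converges to a cone $(\mathcal C,o)$ and $y_j\to y$, where $d(o,y)=1$.

The volume ratio of $B_r(y)\subset \mathcal C$ is nonincreasing in $r$ and tends to $\theta_*$ as $r\to\infty$. By Lemma 3.2 and volume convergence, its limit as $r\to0$ is at most $\theta_*$. Hence it is constant. By (R1), $y$ is a second vertex, and $\mathcal C$ splits off a line.

Lemma 3.3 now gives $X=\mathbb R^4\times X'$. If $n=1$, then $X$ is flat. If $n>1$, then $X'$ is a bubble of smaller dimension. Both are contradictions. ∎

**Proof of Theorems 3 and 4.** Lemma 3.2 and Proposition 3.5 show that the estimate of Theorem 3 holds for every admissible manifold with $|\nu|\le1$. This proves Theorem 3.

For Theorem 4, apply the same estimate to $R^{-2}g$. It gives $|\mathrm{Rm}|\le CR^{-2}$ for all $R$, so $g$ is flat. A complete flat manifold with Euclidean volume growth is Euclidean. ∎

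**Proof of Theorem 1.** The form $(\sum\omega_a\wedge\omega_a)^n$ is a fixed positive multiple of the volume form. By (1), $\operatorname{vol}(M)=c_n\int_Mp_1(Q)^n$ with $c_n>0$. The integral is a positive integer, so $\operatorname{vol}(M)\ge c_n$.

The diameter bound and Bishop–Gromov give a lower bound for the volume of every unit ball. Theorem 3 then bounds the curvature. So every sequence of such manifolds subconverges smoothly to a closed QK manifold with $\nu=-1$. By (R4), the subsequence is eventually isometric to its limit. ∎

## 4. Three lemmas in dimension four

From now on $n=1$ and $\nu=-1$. Thus $Q=\Lambda^+$, $\mathrm{Ric}=-3g$ and $F=\omega$.

To prove Theorem 2 we must bound the diameter. A spectral gap and the index theorem will bound the number of regions that do not collapse to an interval. A Chern–Simons invariant will then show that a region collapsing to an interval cannot close up.

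Let $H$ and $E$ be the local positive and negative spinor bundles. For an integer $\ell\geq2$, the bundle $S^{2\ell}H$ is globally defined. It is associated to $Q$ by the spin-$\ell$ representation $\rho$ of $(\mathbb R^3,\times)$. If $\epsilon_1,\epsilon_2,\epsilon_3$ is the standard basis, then
$$\|\rho(v)\|=\ell|v|,\qquad \sum_a\rho(\epsilon_a)^2=-\ell(\ell+1).$$

Call $y\in M$ *$\ell$-active* if there is a section $\psi$ of $S^{2\ell}H$, supported in $B_1(y)$, with
$$\int|\nabla\psi|^2<4\ell\int|\psi|^2 .$$

**Lemma 4.1.** *If $M$ is closed, a family of disjoint unit balls with $\ell$-active centres has at most $C(\ell)\chi(M)$ members.*

*Proof.* By (1), the curvature of $H$ is self-dual. Since $g$ is Einstein, the curvature of $E$ is anti-self-dual. Self-dual forms act trivially on $E$, and anti-self-dual forms act trivially on $H$.

Consider the Dirac operator twisted by $S^lH$. On $H\otimes S^lH$, the twisting term in the Lichnerowicz formula is a fixed multiple of $\sum_a\rho_H(\epsilon_a)\otimes\rho_{S^lH}(\epsilon_a)$. It equals $-l$ on $S^{l+1}H$ and $l+2$ on $S^{l-1}H$. The multiple is determined by the case $l=1$, where this term must cancel $\mathrm{scal}/4=-3$ on functions.

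Put $k=2\ell\ge4$, and let $D:\Gamma(H\otimes S^{k-1}H)\to\Gamma(E\otimes S^{k-1}H)$ be the twisted Dirac operator. It is globally defined. The operator $D^*D$ preserves the summand $S^kH$, and
$$D^*D=\nabla^*\nabla-(k+2)\ \text{ on }S^kH,\qquad DD^*=\nabla^*\nabla-3 .$$

The bundle $E\otimes S^{k-1}H$ is also a summand of $H\otimes(S^{k-2}H\otimes E)$. The Lichnerowicz formula for this second twisting gives $\nabla^*\nabla\ge3+(k-2)$ on it. Hence $DD^*\ge k-2>0$.

So $D$ is surjective, and every nonzero eigenvalue of $D^*D$ is at least $k-2$. The number of eigenvalues of $\nabla^*\nabla$ on $S^kH$ below $2k=4\ell$ is therefore at most
$$\operatorname{ind}D=-\frac{k}{8}\,\tau+\frac{k(k^2-1)}{24}\,(2\chi+3\tau),$$
where $\tau$ is the signature. The min-max principle and the Hitchin–Thorpe inequality $3|\tau|\le2\chi$ finish the proof. ∎

**Lemma 4.2.** *Suppose $(M_j,y_j)\to(Y,y)$ with uniformly bounded curvature on $B_1(y_j)$, and suppose the dimension in (R6) is $d\ge2$. Then for some $\ell$, infinitely many $y_j$ are $\ell$-active.*

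*Proof.* Put $q=4-d\le2$. Take a local model $B\times\mathbb R^q$, with coordinates $(x,t)$, over a small regular ball near $y$. It suffices to find, for some $\ell$, a section that is independent of $t$, has compact support in $x$, and has Rayleigh quotient less than $4\ell$. Indeed, using Gram–Schmidt frames, such a section descends to $B\times(\Gamma_j\backslash\mathbb R^q)$, and the Rayleigh quotients converge.

*The connection.* After linear changes of $x$ and $t$, and a shear $t\mapsto t+Lx$, the coordinate fields are orthonormal at $x=0$. Choose a $t$-independent frame of $Q$ that is parallel along rays in $x$. Since $F=\omega$, each coordinate field $\partial$ satisfies
$$\alpha(\partial)=m(\partial)+c(\partial)\,\omega(x,\partial)+O(|x|^2), \tag{4}$$
where $\omega$ is evaluated at the origin. For $\partial=\partial_{x_a}$ we have $m=0$ and $c=\frac12$. For $\partial=\partial_{t_a}$ we have $m=m_a:=\alpha(\partial_{t_a})|_{x=0}$ and $c=1$. Put $m_a=0$ if $q<a\le2$. If $q=2$, then
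$$|m_1\times m_2|=|\omega(\partial_{t_1},\partial_{t_2})|=1 .$$

*The vector.* The complex matrix $\rho(m_1)+i\rho(m_2)$ is skew-symmetric of odd size. Choose a unit vector $w$ in its kernel. Expanding $|\rho(m_1)w+i\rho(m_2)w|^2=0$ gives
$$|\rho(m_1)w|^2+|\rho(m_2)w|^2=|\langle\rho(m_1\times m_2)w,w\rangle| .$$
This is zero if $q\le1$, and at most $\ell$ if $q=2$. The vectors $I_ax$ are orthogonal of length $|x|$, so we also have
$$\sum_\partial|\rho(\omega(x,\partial))w|^2=\ell(\ell+1)|x|^2 .$$

*The section.* Let $\psi=\phi w$, where $\phi$ is $e^{-\ell|x|^2/2}$ times a fixed radial cutoff. As $\phi$ is real,
$$|\nabla\psi|^2=|d\phi|^2+\phi^2|\rho(\alpha)w|^2 .$$
For the weight $\phi^2$, the mean of $|x|^2$ is $d/(2\ell)$ up to an exponentially small error. The contributions to the Rayleigh quotient are as follows.

* The term $|d\phi|^2$ gives $d\ell/2$.
* The linear term of (4) gives at most $d(\ell+1)/2$, and a quarter of this if $q=0$.
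* The constant term of (4) gives at most $\ell$ if $q=2$, and zero otherwise.
* The cross term between the constant and linear terms is odd in $x$, so it integrates to zero.
* The remainder in (4), the variation of the metric and the cutoff give $O(\sqrt\ell)$.

For $q=0,1,2$ the totals are at most $\frac52\ell$, $3\ell$ and $3\ell$ respectively, up to $O(\sqrt\ell)$. Each is less than $4\ell$ for large $\ell$. ∎

We next compute the local models with $d=1$. These metrics are known, and they include the real and complex hyperbolic cusps. What we need is their Chern–Simons form
$$\mathrm{cs}=\sum_a\alpha_a\wedge d\alpha_a+2\,\alpha_1\wedge\alpha_2\wedge\alpha_3,\qquad d\,\mathrm{cs}=\sum_aF_a\wedge F_a=6\,d\mathrm{vol}.$$

**Lemma 4.3.** *Let $ds^2+g_s$ be an $N$-invariant QK metric with $\nu=-1$ on $J\times N$, where $J$ is an interval and $N$ is nilpotent of dimension three.*

1. *In an invariant frame, $\mathrm{cs}$ restricts on each orbit to $z+z^{-1}$ times its volume form, for some real $z=z(s)\ne0$.*
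2. *If $J=\mathbb R$, the shape operator $h=\frac12g_s^{-1}\partial_sg_s$ satisfies either $h\ge1/\sqrt2$ everywhere or $h\le-1/\sqrt2$ everywhere.*

*Proof.* On a given orbit choose an invariant oriented orthonormal coframe with $de^1=de^2=0$ and $de^3=\lambda\, e^1\wedge e^2$. Extend it by parallel transport in $s$, and put $\omega_a=ds\wedge e^a+e^b\wedge e^c$. Let $A$ be the matrix with columns $m_a=\alpha(e_a)$.

On the orbit, $F=\omega$ reads
$$m_2\times m_3=\epsilon_1,\qquad m_3\times m_1=\epsilon_2,\qquad m_1\times m_2+\lambda m_3=\epsilon_3 .$$
The first two equations give $m_3=z\epsilon_3$ with $z\ne0$, and $m_a\equiv\epsilon_a/z$ modulo $\epsilon_3$ for $a=1,2$. The third then gives
$$A=\operatorname{diag}(z^{-1},z^{-1},z),\qquad\lambda z=1-z^{-2}.$$
The coefficient of $\mathrm{cs}$ is $\lambda z^2+2/z=z+1/z$. This proves the first assertion. Note that $z=1/\det A$ does not depend on the choice of oriented orthonormal coframe.

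The $ds$-components of $d\omega_a=\alpha_c\wedge\omega_b-\alpha_b\wedge\omega_c$ give
$$(\operatorname{tr}h)\,\mathrm{Id}-h=\operatorname{diag}(z+z^{-1},\ z+z^{-1},\ 2z^{-1}+\lambda).$$
Hence $h$ is diagonal, with
$$h_1=h_2=\frac{3z^2-1}{2z^3},\qquad h_3=z+\frac1z-h_1 .$$
The $ds$-components of $F=\omega$ give $A'+Ah=\mathrm{Id}$. So $(\log|\det A|)'=\operatorname{tr}A^{-1}-\operatorname{tr}h$, that is,
$$z'=\frac{(1-z^2)(2z^2-1)}{2z^2}.$$

Solutions with $|z|>1$ blow up in finite time in one direction. Solutions with $0<|z|<1/\sqrt2$ reach zero in finite time in one direction. Thus $1/\sqrt2\le|z|\le1$ if $J=\mathbb R$. For $z>0$ in this range, $h_1\in[1/\sqrt2,1]$ and $h_3\ge1$. Both are odd in $z$, which proves the second assertion. ∎

## 5. Proof of Theorem 2

By Theorem 1 it suffices to bound the diameter. Suppose $\chi(M_j)\le\chi_0$ and $\operatorname{diam}M_j\to\infty$. By the Chern–Gauss–Bonnet formula, $\int_{M_j}|\mathrm{Rm}|^2$ is bounded.

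Choose $x_j\in M_j$ **minimising the volume of the unit ball**, and put $v_j=\operatorname{vol}B_1(x_j)$. Pass to a subsequence such that
$$(M_j,x_j,\operatorname{vol}/v_j)\to(X,x,\mathfrak m)$$
and $|\mathrm{Rm}|^2d\mathrm{vol}$ converges to a finite measure $\mathfrak e$ on $X$. The space $X$ is noncompact. By Bishop–Gromov, metric spheres are $\mathfrak m$-null, so $\mathfrak m$ has no atoms. The choice of $x_j$ gives
$$\mathfrak m(B_1(y))\ge1\quad\text{for all }y\in X. \tag{5}$$

Choose unit-speed minimising geodesics $\gamma_j$ from $x_j$ that converge to a ray $\gamma$. Put
$$V(t)=\mathfrak m\big(B_1(\gamma(t))\big),\qquad w(t)=\max\{\operatorname{dist}(y,\gamma):d(y,\gamma(t))\le1\}.$$
The corresponding functions $V_j,w_j$ on $M_j$ converge pointwise to $V,w$.

### Step 1. A dichotomy along the ray

We claim that for all large $t$ at least one of the following holds:

* **(up)** $V(t)\ge V(t-10)$ and $w(t+10)\ge2w(t)$;
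* **(down)** $V(t+10)\le V(t)/2$.

Suppose both fail at times $t_i\to\infty$. We may assume $t_{i+1}>t_i+2$. After passing to a diagonal subsequence in $j$, for each $(i,\ell)$ the point $\gamma_j(t_i)$ is $\ell$-active either for all large $j$ or for no large $j$. For fixed $\ell$, Lemma 4.1 allows the first alternative for only finitely many $i$.

We can therefore choose $j=j(i)$ so large that, with $y_i=\gamma_j(t_i)$:

* both alternatives fail for $V_j,w_j$ at $t_i$, since failure is expressed by strict inequalities;
* $\gamma_j$ has length at least $2t_i$;
* $\int_{B_{t_i/2}(y_i)}|\mathrm{Rm}|^2\to0$, since $\mathfrak e$ is finite;
* for each $\ell$, only finitely many $y_i$ are $\ell$-active.

Let $Y$ be a pointed limit of $(M_{j(i)},y_i)$. It contains a line, the limit of the $\gamma_j$. By (R5) the curvature is locally uniformly bounded over all of $Y$. By Lemma 4.2 the dimension of $Y$ is one, so $Y=\mathbb R$ by (R7).

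Let $s$ be the coordinate on $Y$ that vanishes at the base point and increases along $\gamma_j$. Applying (R6) on an exhaustion by intervals, we obtain a local model on $\mathbb R\times N$. Lemma 4.3(2) applies to it. The renormalised limit measure has a density whose logarithmic derivative is $\operatorname{tr}h$.

If $h\le-1/\sqrt2$, then (down) holds for $V_j$ when $i$ is large. This is a contradiction.

Suppose $h\ge1/\sqrt2$. Then $V_j(t_i)\ge V_j(t_i-10)$ for large $i$. Write the invariant approximating metrics as $ds^2+g_{i,s}$, and let $\delta_i(s)$ be the intrinsic diameter of the fibre over $s$. For large $i$,
$$\delta_i(s')\ge e^{(s'-s)/2}\,\delta_i(s)\qquad(-20\le s\le s'\le20).$$

Every point of $B_1(y_i)$ lies on a fibre with $|s|<2$, and $\gamma_j$ crosses that fibre. Hence $w_j(t_i)\le2\delta_i(2)$.

For a lower bound, note that $t\mapsto s(\gamma_j(t_i+t))$ converges to the identity and has bounded second derivative. So the angle between $\gamma_j'$ and $\partial_s$ tends to zero. Let $\delta\ge\delta_i(9)$ be the diameter of the fibre through $\gamma_j(t_i+10)$. This fibre contains a point $y$ at intrinsic distance at least $\delta/2$ from $\gamma_j(t_i+10)$.

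On the $3\delta$-neighbourhood of the fibre, projection along $\partial_s$ is $(1+o(1))$-Lipschitz. It sends the part of $\gamma_j$ in that neighbourhood to a curve of length $o(\delta)$. Hence $\operatorname{dist}(y,\gamma_j)\ge\delta/3$, and
$$w_j(t_i+10)\ge\tfrac13\delta_i(9)\ge\tfrac13e^{7/2}\delta_i(2)\ge2w_j(t_i).$$
So (up) holds, again a contradiction. This proves the claim.

### Step 2. The limit is a line or a half-line

If (down) holds at a large time $t$, then (up) fails at $t+10$. So (down) holds at $t+10$, and inductively at $t+10k$ for all $k$. This contradicts (5).

Hence (up) holds for all large $t$. Since $w\le1$, it follows that $w(t)=0$ for large $t$. The ball $B_1(\gamma(t))$ is then an interval. By (R7), $X$ is $\mathbb R$ or $[0,\infty)$. In particular the sequence collapses, so $v_j\to0$.

### Step 3. The Chern–Simons obstruction

Let $\Sigma\subset X$ be the finite set consisting of the atoms of $\mathfrak e$ of mass at least $\varepsilon$, together with the endpoint of $X$ if there is one. By (R5) and (R6), $\mathfrak m$ has a smooth positive density $f$ on $X\setminus\Sigma$. For $b\notin\Sigma$, the fibres $Y_{j,b}\subset M_j$ satisfy $\operatorname{vol}(Y_{j,b})/v_j\to f(b)$.

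A closed oriented hypersurface $Y$ has a Chern–Simons invariant $\mathrm{CS}(Y)\in\mathbb R/4\pi^2\mathbb Z$, determined by the connection on $Q|_Y$ [CS]. It equals $\int_Y\mathrm{cs}$ in any global frame, and it is multiplied by the degree under finite coverings. For a compact region $\Omega$,
$$6\operatorname{vol}(\Omega)\equiv\mathrm{CS}(\partial\Omega)\pmod{4\pi^2\mathbb Z}. \tag{6}$$

Each $Y_{j,b}$ has a nilmanifold cover of bounded degree. Let $K$ be a common multiple of the possible degrees. On this cover, orthonormalise an invariant frame. Its connection forms converge uniformly, with derivatives, to those of the local model. By Lemma 4.3(1), along a subsequence,
$$\mathrm{CS}(Y_{j,b})\equiv v_j\big(6\kappa(b)+o(1)\big)\pmod{\tfrac{4\pi^2}{K}\mathbb Z},\qquad \kappa(b):=\frac{z+z^{-1}}6f(b). \tag{7}$$
Since $|z+z^{-1}|\ge2$, we have $|\kappa(b)|\ge f(b)/3$.

Let $a<b$ lie outside $\Sigma$. Apply (6) and (7) to the region between $Y_{j,a}$ and $Y_{j,b}$. This region may lie over points of $\Sigma$, since (6) needs no curvature bound in the interior. Both sides of the resulting congruence are $O(v_j)$. As $v_j\to0$, the congruence is an equality for large $j$. Dividing by $6v_j$ gives
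$$\kappa(b)-\kappa(a)=\mathfrak m([a,b]).$$
If $X=[0,\infty)$, the same argument for the region over $[0,b]$ gives $\kappa(b)=\mathfrak m([0,b])$.

If $X=[0,\infty)$, define $\Theta(s)=\mathfrak m([0,s])$. If $X=\mathbb R$, fix $a\notin\Sigma$ and a subsequence defining $\kappa(a)$, and define $\Theta(s)=\kappa(a)+\int_a^sf$. In both cases $\Theta$ is locally absolutely continuous. For each $b\notin\Sigma$, a further subsequence gives $\Theta(b)=\kappa(b)$. Therefore
$$0<\Theta'=f\le3|\Theta|\qquad\text{on }X\setminus\Sigma. \tag{8}$$

The function $\Theta$ has a zero. On the half-line it vanishes at $0$. On the line it takes every real value, because both ends have infinite measure by (5). Gronwall's inequality and (8) now force $\Theta\equiv0$, which contradicts $\Theta'>0$.

The diameters are therefore bounded, and Theorem 2 follows from Theorem 1. ∎
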